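\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{obs}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\cross}{cr}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\ord}{ord}
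\DeclareMathOperator{\var}{var}

\title{Hitting Sets for Multilinear Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we construct explicit hitting sets of size $\exp(2^{O(\sqrt{\log s})})$ for \emph{multilinear formulas} of size $s$, of any depth and over any field. In particular, for every $\eps>0$ there is a $c>0$ such that $n$-variate multilinear formulas of size $n^{c\log n}$ have a deterministic black-box identity test that makes $2^{O(n^{\eps})}$ queries. This matches the $n^{\Omega(\log n)}$ lower bound of Raz (J.~ACM, 2009): replacing $O(\sqrt{\log s})$ by $o(\sqrt{\log s})$ would give a stronger lower bound.

The best previous running time that we know for this model is $\exp(2^{O(\sqrt{\log s}\,\log\log s)})$. Goel (2026) derived it for general low-degree circuits over the integers from the recent lower bounds for the permanent. For formulas of size $n^{c\log n}$, that bound is worse than brute force.

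Our proof is elementary and uses no lower bound for general circuits. We show that the product decompositions used in the partial derivative matrix method already imply hitting sets. This gives a passage from hardness to randomness within the multilinear setting, where Oliveira, Shpilka \& Volk (Comput.\ Complex., 2016) observed that none was known.
\end{abstract}

\section{Introduction}

\subsection{Background on Identity Testing}

An \emph{algebraic formula} over a field $\F$ is a rooted binary tree with variables or constants at the leaves and the operations $+$ and $\times$ at the other nodes. Each node computes a polynomial in the natural way. We measure the \emph{size} of a formula by its number of leaves. Allowing intermediate results to be reused gives an \emph{algebraic circuit}.

\emph{Polynomial identity testing} (PIT) is the task of deciding whether a formula or circuit computes the zero polynomial. Evaluation at a random point solves it, and the challenge is to do without randomness. In the \emph{black-box} version, the algorithm may only evaluate the polynomial. It then needs a \emph{hitting set}: a set of points such that every non-zero polynomial in the class is non-zero on at least one of them.

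Hitting sets and lower bounds are closely tied. A non-zero polynomial that vanishes on a hitting set is hard, and can be found by linear algebra \cite{HS80,Agr05}. In the other direction, Kabanets and Impagliazzo \cite{KI04} turn a polynomial that is hard for general circuits into a hitting set for general circuits. This second direction depends on closure properties that restricted models often lack.

\subsection{Multilinearity: Lower Bounds without Algorithms}

A polynomial is \emph{multilinear} if it has degree at most one in each variable, and a formula is multilinear if all its nodes compute multilinear polynomials. The cube $\{0,1\}^n$ hits every $n$-variate multilinear polynomial, so the bound to beat is $2^n$.

More than twenty years ago, Raz \cite{Raz06,Raz09} proved lower bounds of $n^{\Omega(\log n)}$ for multilinear formulas. In other words, some explicit polynomial in $2^{O(\sqrt{\log s})}$ variables is too hard for size $s$. If this hardness could be converted into randomness, it would give hitting sets of size $\exp(2^{O(\sqrt{\log s})})$. However, the conversion in \cite{KI04} substitutes polynomials on overlapping sets of variables into the formula, and this destroys multilinearity. Derandomizing PIT for multilinear formulas became a well-known open problem (see \cite{SY10}). Oliveira, Shpilka and Volk \cite{OSV16} point out that no way was known to obtain an identity test from multilinear lower bounds.

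\subsection{Our Results}

Our main result attains the bound that Raz's theorem predicts. Throughout, $n,s\geq 2$, and we are given a set $\Omega$ of $n^2+1$ field elements. As usual, $\Omega$ is taken from an extension if $\F$ is too small. A hitting set is \emph{explicit} if it can be listed, starting from $\Omega$, with a number of bit operations and field operations that is polynomial in the stated bound on its size.

\begin{theorem}[Hitting Sets for Multilinear Formulas]\label{thm:main}
Let $\F$ be any field and let $s\geq n$. The $n$-variate multilinear formulas of size at most $s$ over $\F$ have an explicit hitting set of size $\exp(2^{O(\sqrt{\log s})})$.
\end{theorem}

Taking $s=n^{c\log n}$ gives size $\exp(n^{O(\sqrt c)})$, which is the statement in the abstract. The theorem cannot be improved substantially without new lower bounds. Explicit hitting sets of size $\exp(2^{o(\sqrt{\log s})})$ would have fewer than $2^n$ points at $s=n^{c\log n}$, for every constant $c$ and all large $n$. Solving a linear system with $2^n$ unknowns would then produce a multilinear polynomial with no multilinear formula of size $n^{c\log n}$. We know of no lower bound of this strength.

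The same proof handles a stronger model, in which each leaf is an entire branching program.

\begin{definition}[Extended Formulas]\label{def:extended}
A multilinear \emph{read-once oblivious algebraic branching program} (ROABP) of width $w$ is an expression $c^{\top}(A_1+x_{u_1}B_1)\cdots(A_m+x_{u_m}B_m)\,c'$. Here the $u_i$ are distinct, the $A_i$ and $B_i$ are constant $w\times w$ matrices, and $c,c'\in\F^w$. A \emph{$w$-extended formula} is a formula with such programs at its leaves, each in its own variable order. We write $\var(v)$ for the set of variables that appear in the leaves below a node $v$, and we require the two children of each product gate to have disjoint sets of variables.
\end{definition}

\begin{theorem}[Branching Programs at the Leaves]\label{thm:extended}
Over any field, the $n$-variate $w$-extended formulas with at most $s$ leaves have an explicit hitting set of size $\exp\big(2^{O(\sqrt{\log s})}\cdot\log^{O(1)}(nw)\big)$.
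\end{theorem}

Thus the bound of Theorem~\ref{thm:main} survives even when the leaves have width $\exp(2^{\sqrt{\log s}})$.

\subsection{The Hardness-to-Randomness Perspective}

Multilinear lower bounds usually begin by writing the polynomial as a short sum of products, each with many factors on disjoint sets of variables. Both theorems above follow from the fact that such a decomposition is enough for a hitting set, provided that it is available on every large subset of the variables.

\begin{definition}[Decomposable Polynomials]\label{def:decomp}
Let $t,r\geq1$ and $K\geq L\geq 2$ be integers. A multilinear polynomial $f$ is \emph{$(t,r,L,K)$-decomposable} if, for every set $X$ of at least $K$ variables, $f$ is a sum of at most $t$ \emph{terms} of the following kind. Each term has its own partition $X=X_1\sqcup\cdots\sqcup X_L$ with all $|X_j|\geq|X|/K$. It is a sum of at most $r$ products $g_1\cdots g_L$, where $g_j$ is multilinear and involves no variable of $X\setminus X_j$.
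\end{definition}

Note that nothing is assumed about the complexity of the factors $g_j$.

\begin{theorem}[Hitting Sets from Decompositions]\label{thm:decomp}
Over any field, the $n$-variate $(t,r,L,K)$-decomposable polynomials have an explicit hitting set of size $\exp\big(\poly(K,\,t^{1/L},\,\log r,\,\log n)\big)$.
\end{theorem}

\subsection{Related Work}

Direct constructions were known for several restricted classes of multilinear formulas. These include depth-four formulas of bounded top fan-in \cite{SarafV18} and formulas that read each variable a bounded number of times \cite{AvMV15}. The closest work in the multilinear setting is \cite{OSV16}. For polynomial-size multilinear formulas of depth three or four, it gives hitting sets of size $\exp(\widetilde O(n^{2/3}))$. It also treats \emph{regular} formulas, with a saving that decays exponentially in the depth. Quasi-polynomial hitting sets are known for a single ROABP \cite{FS13,FSS14,AGKS15} and for sums of constantly many \cite{GKST17}. In characteristic zero, constant-depth circuits have subexponential hitting sets even without multilinearity \cite{LST21,AF22}.

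For unrestricted depth, the best previous bound that we know comes from general circuits. In November 2026, preprints of Anthropic and OpenAI gave super-polynomial circuit lower bounds for the $m\times m$ permanent in characteristic other than two. As reported by Goel \cite{Goel26}, the stronger of them is $\exp(\Omega(\log^2m/(\log\log m)^2))$. Combining it with \cite{KI04}, Goel tests integer circuits whose size, degree and coefficient length are at most $s$ in deterministic time $\exp(2^{O(\sqrt{\log s}\,\log\log s)})$. That result covers a far larger class than ours, and it already gives time $2^{n^{o(1)}}$ for polynomial-size multilinear formulas over the integers.

For multilinear formulas, Theorem~\ref{thm:main} removes the factor $\log\log s$ from the top exponent. It therefore beats brute force up to size $n^{\Omega(\log n)}$, where the earlier bound does so up to size $n^{\Omega(\log n/(\log\log n)^2)}$. It also holds in every characteristic, and it does not depend on the new lower bounds.

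\subsection{Proof Overview}

We first isolate the property of formulas that the rank method provides. We then explain how vanishing on a generator conflicts with this property, and how the conflict gives a hitting set.

\paragraph{What the rank method provides:}
Pair up some of the variables, and send one variable of each pair to the rows of the partial derivative matrix \cite{Nisan91,Raz09} and the other to the columns. Call the matching \emph{full} if the matrix is non-singular however the pairs are oriented. A decomposition supplies a short list of cuts, namely its parts. If many pairs cross every cut, then a random orientation unbalances some factor of every term, and the matrix is singular. Hence every full matching crosses some cut only a few times. We call polynomials with this property \emph{tame}.

This step uses known techniques. The analysis of randomly oriented pairs is due to Dvir, Malod, Perifel and Yehudayoff \cite{DMPY12}, and we use it in the form found in \cite{KS23,CKSS24}. For the leaves of an extended formula we use the method of Chatterjee, Kush, Saraf and Shpilka \cite{CKSS24}. They slice a branching program into many pieces, so that imbalance is likely enough to survive a union bound over all summands.

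\paragraph{From vanishing to rank:}
Call a set of variables \emph{fatal} if substituting the Shpilka--Volkovich generator \cite{SV15} into those variables alone makes $f$ zero. Take any two variables $x_u,x_v$ in a minimal fatal set. After a shift and a substitution, $f$ becomes $x_uf_1+x_vf_2+x_ux_vf_3$ with $f_1,f_2\neq0$. Its matrix is block triangular, so any matching that is full for both $f_1$ and $f_2$ can be extended by the pair $\{u,v\}$. As in Pajor's proof of the Sauer--Shelah lemma \cite{Pajor85}, one of $f_1,f_2$ then has noticeably fewer full matchings than $f$.

We count only matchings that cross all the cuts at a steady rate. Exponential weights on the cuts enforce this, much as they enforce few crossings in \cite{CW89}. By tameness these matchings are small, so their number cannot drop many times.

\paragraph{Local and non-local fatal sets:}
The count is guaranteed to drop only if $u$ and $v$ are far apart in a metric defined by the weighted cuts. The main difficulty is that all the minimal fatal sets could have small diameter. In that case we cover the variables by small, slightly overlapping balls, and use induction on each ball.

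For this induction to be affordable, it must track a quantity that adds up over the balls. We use the \emph{cost} of a set $W$, which is the number of variables that must be removed from $W$ to make it non-fatal. For a polynomial of degree $D$ and a pseudorandom set of density about $1/q$, the expected cost is trivially at most $D/q$. We show that it is $O(D/(q\log n))$. Each level of the induction increases the error and the seed length only additively.

\paragraph{From low cost to a hitting set:}
About $q\log n$ pseudorandom sets cover all the variables. We substitute into them one at a time, in the manner of Ajtai and Wigderson \cite{AW85}, at a total cost of at most $D/2$. This gives a shift of $f$ that has a monomial of degree at most $D/2$. Shifting to create a small monomial is a familiar strategy from \cite{ASS13,FSS14}. After $O(\log n)$ shifts the constant term is non-zero.

\subsection{Structure of the paper}
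Section~\ref{sec:prelim} introduces full matchings, tameness and fatal sets. Section~\ref{sec:hitting} constructs hitting sets for tame polynomials. Section~\ref{sec:tame} shows that our models are tame and proves Theorems~\ref{thm:main}, \ref{thm:extended} and~\ref{thm:decomp}. A standard covering lemma is proved in Appendix~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base two. We identify the variable $x_u$ with $u\in[n]$, and a multilinear monomial with a subset of $[n]$. A \emph{monomial of $f$} is one whose coefficient in $f$ is non-zero. Our hypotheses persist under field extensions, and our hitting sets depend on the field only through $\Omega$. We may therefore assume that $\F$ is infinite.

For $a\in\F^n$ and $W\subseteq[n]$, let $a_W$ agree with $a$ on $W$ and be zero elsewhere. Let $f|_{W\gets a}$ be the result of setting $x_u=a_u$ for all $u\in W$. We still regard it as an element of $\F[x_1,\ldots,x_n]$. The \emph{$X$-degree} of a monomial $S$ is $|S\cap X|$. The \emph{lowest $X$-part} of $f\neq 0$ consists of its monomials of least $X$-degree, with their coefficients.

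\subsection{Full Matchings and their Properties}

Let $f$ be multilinear and let $Y,Z\subseteq[n]$ be disjoint. View $f$ as a polynomial in the variables $Y\cup Z$, over the field of rational functions in the remaining variables. The \emph{partial derivative matrix} $\PD_{Y,Z}(f)$ has a row for each $A\subseteq Y$ and a column for each $B\subseteq Z$. Its $(A,B)$ entry is the coefficient of the monomial $A\cup B$.

\begin{definition}[Full Matchings]
A \emph{matching in $X$} is a set $M$ of disjoint pairs of elements of $X$. An \emph{orientation} $(Y,Z)$ of $M$ puts one element of each pair in $Y$ and the other in $Z$. We say that $M$ is \emph{full for $f$} if $\det\PD_{Y,Z}(f)\neq0$ for every orientation of $M$.
\end{definition}

The empty matching is full for every $f\neq0$. A matching that uses a variable on which $f$ does not depend is never full, since the matrix has a zero row or column. For $A\subseteq[n]$, let $\cross_A(M)$ be the number of pairs of $M$ with exactly one element in $A$.

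\begin{definition}[Tame Polynomials]\label{def:tame}
Let $\kappa\geq2$ be an integer. A multilinear polynomial $f$ is \emph{$\kappa$-tame} if, for every $X\subseteq[n]$ with $|X|\geq\kappa$, there is a family $\calA$ of at most $2^\kappa$ subsets of $X$ such that:
\begin{itemize}
\item every $A\in\calA$ satisfies $|A|\geq|X|/\kappa$ and $|X\setminus A|\geq|X|/\kappa$, and
\item every matching $M$ in $X$ that is full for $f$ has $\cross_A(M)<\kappa$ for some $A\in\calA$.
\end{itemize}
\end{definition}

\begin{claim}\label{clm:closure}
Let $g$ be a shift $f(x+b)$, a restriction $f|_{W\gets a}$, or the lowest $X$-part of $f$. Then every matching that is full for $g$ is full for $f$. In particular, if $f$ is $\kappa$-tame then so is $g$.
\end{claim}

\begin{proof}
Suppose that $|Y|=|Z|$ and $\det\PD_{Y,Z}(f)=0$. We show that the same holds for $g$.

Shifting the variables in $Y\cup Z$ multiplies the matrix on both sides by invertible matrices. Shifting the other variables shifts its determinant. For a restriction, either $W$ meets $Y\cup Z$ and the new matrix has a zero row or column, or the new determinant is a restriction of the old one.

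Finally, let $g$ be the lowest $X$-part, of $X$-degree $D$. Obtain $f_\lambda$ from $f$ by multiplying each variable of $X$ by $\lambda$ and dividing the result by $\lambda^D$. Then $f_\lambda$ is polynomial in $\lambda$, and $f_0=g$. For $\lambda\neq0$ we have only rescaled rows, columns and variables, so $\det\PD_{Y,Z}(f_\lambda)=0$. As $\F$ is infinite, this also holds at $\lambda=0$.
\end{proof}

\subsection{The Shpilka--Volkovich Generator}

Fix distinct $\alpha_1,\ldots,\alpha_n\in\Omega$ and a power of two $q$, to be chosen in Section~\ref{sec:hitting}. Up to normalization, the generator of \cite{SV15} is the map $G:\F^{2q}\to\F^n$ with coordinates
\[
G_u(y,z)=\sum_{i=1}^q y_i\prod_{v\in[n]\setminus\{u\}}(z_i-\alpha_v).
\]
Each coordinate has degree $n$. Let $\calV$ be the image of $G$.

\begin{obs}\label{obs:SV}
The set $\calV$ is closed under multiplication by scalars, and it contains every vector with at most $q$ non-zero coordinates. If each of two polynomials is non-zero somewhere on $\calV$, then both are non-zero at a common point of $\calV$.
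\end{obs}

Indeed, $G$ is linear in $y$, and setting $z_i=\alpha_u$ makes $y_i$ affect coordinate $u$ alone. The last statement holds because a product of two non-zero polynomials in $(y,z)$ is non-zero.

\subsection{Fatal Sets and their Cost}

\begin{definition}[Fatal Sets]
Let $f\neq0$ be multilinear. A set $W\subseteq[n]$ is \emph{fatal for $f$} if $f|_{W\gets a}=0$ for every $a\in\calV$. For any $W\subseteq[n]$, define
\[
\cost(f,W)=\min\{|R| : R\subseteq W\text{ and }W\setminus R\text{ is not fatal for }f\}.
\]
\end{definition}

The empty set is not fatal, and every superset of a fatal set is fatal.

\begin{claim}\label{clm:cost}
Let $f\neq0$ be multilinear.
\begin{enumerate}
\item (Monotonicity) If $W'\subseteq W$, then $\cost(f,W')\leq\cost(f,W)$.
\item (Monomials) If $S$ is a monomial of $f$, then $\cost(f,W)\leq|S\cap W|$. If moreover $|S\cap W|\leq q$, then $\cost(f,W)=0$.
\item (Sub-additivity) If every minimal fatal subset of $W$ lies in one of the sets $X_1,\ldots,X_m$, then $\cost(f,W)\leq\sum_{e=1}^m\cost(f,W\cap X_e)$.
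\item (Lowest parts) Let $g$ be the lowest $X$-part of $f$, and let $W\subseteq X$. If $a\in\F^n$ and $g|_{W\gets a}\neq0$, then $f|_{W\gets\lambda a}\neq0$ for some $\lambda\in\F$. Consequently, $\cost(f,W)\leq\cost(g,W)$.
\end{enumerate}
\end{claim}

\begin{proof}
Item 1 holds because subsets of non-fatal sets are non-fatal.

For item 2, set the variables of $W\setminus S$ to zero. The monomial $S$ survives and $0\in\calV$, so $W\setminus S$ is not fatal. We can next give values to $S\cap W$ while keeping the polynomial non-zero. If $|S\cap W|\leq q$, the resulting assignment to $W$ comes from a vector in $\calV$.

For item 3, let $R$ be the union of optimal sets $R_e$ for the sets $W\cap X_e$. If $W\setminus R$ were fatal, it would contain a minimal fatal set. That set would lie in some $(W\cap X_e)\setminus R_e$, which is not fatal.

For item 4, let $f^{(d)}$ be the part of $f$ of $X$-degree $d$. Take $f|_{W\gets\lambda a}$ and multiply each variable of $X\setminus W$ by $\lambda$. The result is $\sum_d\lambda^d f^{(d)}|_{W\gets a}$. This is a non-zero polynomial in $\lambda$, which proves the first assertion. The second follows by applying the first to $W\setminus R$, since $\calV$ is closed under scaling.
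\end{proof}

The next lemma connects fatal sets with rank.

\begin{lemma}[Splitting Lemma]\label{lem:split}
Let $V$ be a minimal fatal set for $f$, and let $u,v\in V$ be distinct. There are non-zero polynomials $f_1$ and $f_2$, each obtained from $f$ by substituting constants for the variables of $V$, with the following property. If $M$ is full for both $f_1$ and $f_2$, then $M\cup\{\{u,v\}\}$ is a matching that is full for $f$.
\end{lemma}

\begin{proof}
Neither $V\setminus\{u\}$ nor $V\setminus\{v\}$ is fatal. Applying Observation~\ref{obs:SV} to one coefficient of each restriction, we find a single $a\in\calV$ for which $f|_{V\setminus\{u\}\gets a}$ and $f|_{V\setminus\{v\}\gets a}$ are both non-zero. Obtain $h$ from $f(x+a_V)$ by setting the variables of $V\setminus\{u,v\}$ to zero. Since $f|_{V\gets a}=0$, we have
\[
h=x_uf_1+x_vf_2+x_ux_vf_3,
\]
where $f_1,f_2,f_3$ involve no variable of $V$. The choice of $a$ gives $f_1,f_2\neq0$. They are the values of $h$ at $(x_u,x_v)=(1,0)$ and $(0,1)$, so they are restrictions of $f$ of the required form.

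Let $M$ be full for both. Then $M$ avoids $V$. For every orientation $(Y,Z)$ of $M$,
\[
\PD_{Y\cup\{u\},\,Z\cup\{v\}}(h)=
\begin{pmatrix}0&\PD_{Y,Z}(f_2)\\ \PD_{Y,Z}(f_1)&\PD_{Y,Z}(f_3)\end{pmatrix}
\]
is non-singular. The same is true with $u$ and $v$ exchanged. So the extended matching is full for $h$, and hence for $f$ by Claim~\ref{clm:closure}.
\end{proof}

\subsection{Pseudorandom Sets}

Let $2^e$ be the least power of two that is at least $\max\{n,q\}$. Identify $[n]$ with a subset of the field of order $2^e$, and fix a subset $C$ of that field of size $2^e/q$. Let $\calT$ be the list of the sets $\{u\in[n]:\beta u+\beta'\in C\}$, over all field elements $\beta,\beta'$. Then $|\calT|\leq4\max\{n,q\}^2$. For a uniformly random $T\in\calT$, the events $u\in T$ have probability $1/q$ and are pairwise independent.

For $J\geq0$, let $\calW_J$ be the distribution of $T_0\setminus(T_1\cup\cdots\cup T_J)$, where $T_0,\ldots,T_J$ are independent uniform members of $\calT$. By monotonicity, for fixed $f$ and $X$,
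\begin{equation}\label{eq:mono}
\E_{W\sim\calW_J}[\cost(f,W\cap X)]\quad\text{is non-increasing in }J.
\end{equation}

\section{Hitting Sets for Tame Polynomials}\label{sec:hitting}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:tame}
Over any field, the $n$-variate $\kappa$-tame polynomials have an explicit hitting set of size $\exp(\poly(\kappa,\log n))$.
\end{theorem}

We use the parameters
\[
\Lambda=\lceil\log 4n\rceil,\qquad I=2\kappa\Lambda,\qquad \gamma=\frac1{2I^2},\qquad H=\frac{128\kappa\Lambda}{\gamma^2},\qquad N=2H(32\Lambda I)^2,
\]
and we let $q$ be the least power of two with $q\geq2IN$. Thus $\kappa\leq q\leq\poly(\kappa,\log n)$. The induction below has $I$ levels. Each level runs a process for $N$ rounds, at most $H$ of which can encounter a minimal fatal set of large diameter. For $0\leq i\leq I$, put
\[
n_i=\Big(1-\frac1{2\kappa}\Big)^{-i}\qquad\text{and}\qquad\eps_i=\frac{i}{16\Lambda I}.
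\]
Note that $n_I\geq \exp(\Lambda)\geq n$.

\begin{lemma}[Low Cost Lemma]\label{lem:cost}
Let $0\leq i\leq I$, let $f\neq0$ be $\kappa$-tame, and let $S$ be a monomial of $f$. For every $X\subseteq[n]$ with $|X|\leq n_i$,
\[
\E_{W\sim\calW_{iN}}[\cost(f,W\cap X)]\leq\eps_i\cdot\frac{|S\cap X|}{q}.
\]
\end{lemma}

\begin{proof}
We use induction on $i$. If $i=0$, then $|X|\leq1$ and the cost is zero by item 2 of Claim~\ref{clm:cost}. Assume the statement for some $i<I$, and let $|X|\leq n_{i+1}$.

Let $g$ be the lowest $X$-part of $f$, and let $D\leq|S\cap X|$ be its $X$-degree. By Claim~\ref{clm:closure}, $g$ is $\kappa$-tame. By item 4 of Claim~\ref{clm:cost}, it suffices to show that
\begin{equation}\label{eq:goal}
\E_{W\sim\calW_{(i+1)N}}[\cost(g,W\cap X)]\leq\eps_{i+1}\cdot\frac Dq.
\end{equation}
If $D\leq q$, the left side is zero. So assume that $D>q$. Then $|X|\geq\kappa$, and we fix a family $\calA$ as in Definition~\ref{def:tame} for $g$ and $X$. It is non-empty because the empty matching is full for $g$.

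\paragraph{A potential and a metric.}
For a matching $M$ in $X$, let $\Psi(M)=\sum_{A\in\calA}2^{-\cross_A(M)}$. Call $M$ \emph{spread} if
\[
\Psi(M)\leq2^\kappa(1-\gamma/4)^{|M|}.
\]
For a non-zero restriction $h$ of $g$, let $\calG(h)$ be the set of spread matchings in $X$ that are full for $h$. It contains the empty matching. Every $M\in\calG(h)$ is full for $g$, so tameness gives $\Psi(M)>2^{-\kappa}$, and therefore $|M|\leq8\kappa/\gamma$. Hence
\begin{equation}\label{eq:count}
1\leq|\calG(h)|\leq n^{16\kappa/\gamma}\leq\exp(16\kappa\Lambda/\gamma).
\end{equation}

Say that $A$ \emph{separates} $u$ and $v$ if one of them lies in $A$ and the other does not. For $u,v\in X$, define
\[
d_M(u,v)=\frac1{\Psi(M)}\sum_{\substack{A\in\calA\\ A\text{ separates }u,v}}2^{-\cross_A(M)}
\qquad\text{and}\qquad
d_h(u,v)=\frac1{|\calG(h)|}\sum_{M\in\calG(h)}d_M(u,v).
\]
Each is the probability that a suitably chosen random member of $\calA$ separates $u$ and $v$. So both are pseudometrics with values in $[0,1]$.

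\begin{claim}\label{clm:progress}
Suppose that $V\subseteq X$ is a minimal fatal set for $h$ whose $d_h$-diameter exceeds $\gamma$. Then some substitution of constants for $V$ turns $h$ into a polynomial $h'\neq0$ with $|\calG(h')|\leq(1-\gamma/8)|\calG(h)|$.
\end{claim}

\begin{proof}
Choose $u,v\in V$ with $d_h(u,v)>\gamma$, and let $h_1,h_2$ be given by Lemma~\ref{lem:split}. Both $\calG(h_1)$ and $\calG(h_2)$ are subsets of $\calG(h)$ by Claim~\ref{clm:closure}. Put
\[
\calL=\calG(h)\setminus\big(\calG(h_1)\cap\calG(h_2)\big)
\qquad\text{and}\qquad
\calG'=\{M\in\calG(h):d_M(u,v)\geq\gamma/2\}.
\]
By averaging, $|\calG'|\geq(\gamma/2)|\calG(h)|$.

Consider $M\in\calG'\setminus\calL$. By Lemma~\ref{lem:split}, $M^+=M\cup\{\{u,v\}\}$ is a matching in $X$ that is full for $h$. It is spread, because
\[
\Psi(M^+)=\Big(1-\frac{d_M(u,v)}2\Big)\Psi(M)\leq\Big(1-\frac\gamma4\Big)\Psi(M).
\]
It is not full for $h_1$, which does not depend on $x_u$. So $M\mapsto M^+$ is an injection from $\calG'\setminus\calL$ into $\calL$. It follows that $|\calL|\geq|\calG'|/2\geq(\gamma/4)|\calG(h)|$. One of $\calG(h_1)$ and $\calG(h_2)$ misses at least half of $\calL$, and we take the corresponding polynomial as $h'$.
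\end{proof}

\begin{claim}\label{clm:ball}
Every closed $d_h$-ball of radius $1/(2\kappa)$ in $X$ has at most $n_i$ elements.
\end{claim}

\begin{proof}
Let $u$ be the center. Each $A\in\calA$ separates $u$ from at least $|X|/\kappa$ elements of $X$. So the average of $d_h(u,v)$ over $v\in X$ is at least $1/\kappa$. As $d_h\leq1$, at least a $1/(2\kappa)$ fraction of $X$ lies outside the ball. The ball therefore has at most $(1-\frac1{2\kappa})n_{i+1}=n_i$ elements.
\end{proof}

To handle fatal sets of small diameter, we use the region-growing argument of \cite{AP90,LR99} in the following form. Its proof is in Appendix~\ref{sec:app}.

\begin{lemma}[Covering Lemma]\label{lem:cover}
Let $d$ be a pseudometric on $X\subseteq[n]$, let $P\subseteq X$, and let $0<\eta\leq1$. There are sets $X_1,\ldots,X_m\subseteq X$ such that:
\begin{itemize}
\item each $X_e$ lies in a closed ball of radius $\gamma\Lambda/\eta$,
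\item every non-empty subset of $X$ of diameter at most $\gamma$ lies in some $X_e$, and
\item $\sum_{e}|P\cap X_e|\leq(1+\eta)|P|$.
\end{itemize}
\end{lemma}

\paragraph{A random process.}
Set $g_0=g$. In round $j=1,\ldots,N$, sample a uniform $T_j\in\calT$, and let $Q_j$ be a union of $iN$ further uniform members of $\calT$. All samples are independent. Put
\[
W_j=T_j\setminus Q_j\qquad\text{and}\qquad U_j=(W_j\cap X)\setminus(T_1\cup\cdots\cup T_{j-1}).
\]
Call round $j$ \emph{productive} if $U_j$ contains a minimal fatal set for $g_{j-1}$ whose $d_{g_{j-1}}$-diameter exceeds $\gamma$. In that case, obtain $g_j$ from $g_{j-1}$ by applying Claim~\ref{clm:progress} to such a set. Otherwise, let $g_j=g_{j-1}$. We make all choices by a fixed rule, so that $g_j$ is determined by the first $j$ rounds.

Each productive round multiplies $|\calG(\cdot)|$ by at most $\exp(-\gamma/8)$. By \eqref{eq:count}, there are never more than $128\kappa\Lambda/\gamma^2=H$ productive rounds. We may therefore fix an index $j$ such that round $j$ is productive with probability at most $H/N$.

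The set $U_j$ is distributed as $W\cap X$ for $W\sim\calW_{iN+j-1}$. By \eqref{eq:mono}, the left side of \eqref{eq:goal} is at most $\E[\cost(g,U_j)]$. We bound the contributions of the two kinds of outcome separately.

\paragraph{\underline{Round $j$ is productive:}}
Fix a monomial $S_0$ of $g$, and let $\xi=|S_0\cap X\cap T_j|$. Then $\cost(g,U_j)\leq\xi$ by item 2 of Claim~\ref{clm:cost}. Pairwise independence and $D>q$ give $\E[\xi^2]\leq(D/q)^2+D/q\leq2(D/q)^2$. By the Cauchy--Schwarz inequality, these outcomes contribute at most
\begin{equation}\label{eq:productive}
\sqrt{\frac{2H}N}\cdot\frac Dq=\frac1{32\Lambda I}\cdot\frac Dq.
\end{equation}

\paragraph{\underline{Round $j$ is not productive:}}
Condition on the first $j-1$ rounds only, and write $h=g_{j-1}$. This polynomial is non-zero and $\kappa$-tame. Fix a monomial $S'$ of $h$, and note that $|S'\cap X|\leq D$. Apply Lemma~\ref{lem:cover} with $d=d_h$, $P=S'\cap X$ and $\eta=1/(2I)$. The radius is $\gamma\Lambda/\eta=1/(2\kappa)$, so every $X_e$ has at most $n_i$ elements by Claim~\ref{clm:ball}.

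The polynomial $h$ is obtained from $g$ by fixing variables in $T_1\cup\cdots\cup T_{j-1}$, and this set is disjoint from $U_j$. So every subset of $U_j$ that is fatal for $g$ is fatal for $h$. If round $j$ is not productive, then each minimal fatal set for $h$ inside $U_j$ lies in some $X_e$. Items 3 and 1 of Claim~\ref{clm:cost} then give
\[
\cost(g,U_j)\leq\cost(h,U_j)\leq\sum_e\cost(h,W_j\cap X_e).
\]
The right side is non-negative for every outcome of round $j$, so its expectation bounds the contribution of the unproductive outcomes. Now $h$, $S'$ and the sets $X_e$ are fixed, while $W_j$ has distribution $\calW_{iN}$. By the induction hypothesis, this expectation is at most
\begin{equation}\label{eq:unproductive}
\sum_e\eps_i\frac{|S'\cap X_e|}q\leq\Big(1+\frac1{2I}\Big)\eps_i\frac Dq\leq\Big(\eps_i+\frac1{32\Lambda I}\Big)\frac Dq.
\end{equation}
The last step uses $\eps_i\leq1/(16\Lambda)$. The bound holds for every history of the first $j-1$ rounds, so it also holds on average.

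Since $\eps_{i+1}=\eps_i+1/(16\Lambda I)$, adding \eqref{eq:productive} and \eqref{eq:unproductive} proves \eqref{eq:goal}.
\end{proof}

We next use Lemma~\ref{lem:cost} to lower $\ord(f)$, the least degree of a monomial of $f$. Put $J=IN$ and $\ell=2q\Lambda$. Call a sequence of sets $(B_1,\ldots,B_\ell)$ \emph{admissible} if $B_j=W_j\setminus(W_1\cup\cdots\cup W_{j-1})$ for some sets $W_1,\ldots,W_\ell$ in the support of $\calW_J$. There are at most $|\calT|^{\ell(J+1)}$ admissible sequences.

\begin{lemma}[Halving Lemma]\label{lem:halve}
Let $f\neq0$ be $\kappa$-tame. There are an admissible sequence $(B_1,\ldots,B_\ell)$ and points $a^{(1)},\ldots,a^{(\ell)}\in\calV$ such that the vector $b=\sum_ja^{(j)}_{B_j}$ satisfies $\ord(f(x+b))\leq\ord(f)/2$.
\end{lemma}

\begin{proof}
Let $D=\ord(f)$. If $D=0$, take $b=0$. Otherwise, let $g_0$ be the lowest $[n]$-part of $f$. Sample $W_1,\ldots,W_\ell$ independently from $\calW_J$, and form the sets $B_j$. For $j=1,\ldots,\ell$ in turn, choose by a fixed rule a set $R_j\subseteq B_j$ of size $\cost(g_{j-1},B_j)$ and a point $a^{(j)}\in\calV$ such that
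\[
g_j=g_{j-1}|_{B_j\setminus R_j\gets a^{(j)}}\neq0.
\]
Each $g_{j-1}$ is $\kappa$-tame, has degree at most $D$, and is independent of $W_j$. Lemma~\ref{lem:cost} with $i=I$ and $X=[n]$ gives
\[
\E[|R_j|]\leq\E[\cost(g_{j-1},W_j)]\leq\frac{D}{16\Lambda q}.
\]
So $R=\bigcup_jR_j$ has expected size at most $D/8$, and $|R|>D/2$ with probability at most $1/4$.

Each variable lies in $W_j$ with probability $\frac1q(1-\frac1q)^J\geq\frac1{2q}$, because $q\geq2J$. So the sets $B_j$ fail to cover $[n]$ with probability at most $n\exp(-\Lambda)\leq1/4$.

Fix an outcome in which neither bad event occurs, and let $b'=\sum_ja^{(j)}_{B_j}$. Then $g_0|_{[n]\setminus R\gets b'}=g_\ell\neq0$. By item 4 of Claim~\ref{clm:cost}, $f|_{[n]\setminus R\gets\lambda b'}\neq0$ for some $\lambda$. Hence $f(x+\lambda b')$ remains non-zero when all variables outside $R$ are set to zero, so it has a monomial contained in $R$. Finally, $b=\lambda b'$ has the required form because $\calV$ is closed under scaling.
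\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
For each concatenation $B=(B_1,\ldots,B_{\ell\Lambda})$ of $\Lambda$ admissible sequences, define the polynomial map
\[
\Gamma_B=\sum_{j=1}^{\ell\Lambda}G(y^{(j)},z^{(j)})_{B_j},
\]
with fresh variables in each summand. It has $2q\ell\Lambda$ variables and degree at most $n$. Our hitting set is
\[
\calH=\bigcup_B\Gamma_B\big(\Omega^{2q\ell\Lambda}\big).
\]

Let $f\neq0$ be $\kappa$-tame. Shifts preserve tameness, so we can apply Lemma~\ref{lem:halve} $\Lambda$ times in succession. The final shift of $f$ has order at most $n/2^\Lambda<1$. Hence $f$ is non-zero at the sum of the $\Lambda$ shift vectors, and this sum lies in the image of some $\Gamma_B$. For that $B$, the polynomial $f\circ\Gamma_B$ is non-zero and has degree at most $n^2<|\Omega|$. It is therefore non-zero at some point of the grid $\Omega^{2q\ell\Lambda}$.

Direct enumeration lists $\calH$, and
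\[
|\calH|\leq|\calT|^{\ell\Lambda(J+1)}\,(n^2+1)^{2q\ell\Lambda}=(nq)^{O(q^2\Lambda^2)}=\exp(\poly(\kappa,\log n)).\qedhere
\]
\end{proof}

\begin{remark}
In characteristic zero we may take $\Omega=\{0,\ldots,n^2\}$, and then the points of $\calH$ have integer coordinates of $O(n\log n+\log q)$ bits. Also, Definition~\ref{def:tame} is built from the vanishing of determinants by finite unions and intersections. So the $\kappa$-tame polynomials form a Zariski-closed set, and all our hitting sets work for the closures of the stated classes as well.
\end{remark}

\section{Tameness of Multilinear Formulas}\label{sec:tame}

It remains to verify that our models are tame. We begin with the rank argument, following \cite{DMPY12,KS23,CKSS24}.

\begin{lemma}\label{lem:rank}
Every $(t,r,L,K)$-decomposable polynomial is $\kappa$-tame for every integer
\[
\kappa>\max\big\{K,\ \log(tL),\ 2(\Delta+1)^2\,t^{4/L}\big\},\qquad\text{where }\Delta=2\log(tr).
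\]
\end{lemma}

\begin{proof}
Let $f$ be decomposable. We may assume that $f\neq0$, since the zero polynomial has no full matching. Given $X$ with $|X|\geq\kappa$, fix a decomposition as in Definition~\ref{def:decomp}. Let $\calA$ consist of all parts of all its partitions. Then $|\calA|\leq tL\leq2^\kappa$. Since $L\geq2$, each part and its complement in $X$ have size at least $|X|/\kappa$.

Let $M$ be a matching in $X$ with $\cross_A(M)\geq\kappa$ for all $A\in\calA$. We must show that $M$ is not full. Choose an orientation $(Y,Z)$ uniformly at random. Fix one term, with partition $X_1,\ldots,X_L$, and let
\[
\beta_j=|Y\cap X_j|-|Z\cap X_j|.
\]
The matrix $\PD_{Y,Z}(g_1\cdots g_L)$ is a Kronecker product of matrices of dimensions $2^{|Y\cap X_j|}\times2^{|Z\cap X_j|}$. So the matrix of the term has rank at most
\[
r\prod_{j=1}^L2^{\min\{|Y\cap X_j|,\,|Z\cap X_j|\}}=r\cdot2^{|M|-\frac12\sum_j|\beta_j|}.
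\]
If some $|\beta_j|>\Delta$, this is less than $2^{|M|}/t$.

We now bound the probability that $|\beta_j|\leq\Delta$ for all $j$. Each part is joined by at least $\kappa/2$ pairs to parts of higher index, or by at least $\kappa/2$ pairs to parts of lower index. After reversing the numbering if necessary, at least $L/2$ parts are of the first kind. Reveal the orientation in $L$ stages, where stage $j$ reveals the pairs that meet $X_j$ and have not yet been revealed. Then $\beta_j$ is known after stage $j$.

Suppose that $X_j$ is of the first kind, and condition on the earlier stages. Then $\beta_j$ is a constant plus a sum of $m\geq\kappa/2$ independent uniform signs. It takes each value with probability at most $1/\sqrt m$. Its parity is fixed, so at most $\Delta+1$ of its possible values lie in $[-\Delta,\Delta]$. The conditional probability that $|\beta_j|\leq\Delta$ is thus at most
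\[
\frac{\Delta+1}{\sqrt{\kappa/2}}<t^{-2/L}.
\]
Multiplying over the parts of the first kind, the probability that all $|\beta_j|\leq\Delta$ is less than $1/t$.

By a union bound, there is an orientation under which every term has rank less than $2^{|M|}/t$. The $2^{|M|}\times2^{|M|}$ matrix $\PD_{Y,Z}(f)$ is then singular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
We have $\log t\leq L\,t^{1/L}\leq K\,t^{1/L}$. So Lemma~\ref{lem:rank} applies with $\kappa=\poly(K,t^{1/L},\log r)$, and the result follows from Theorem~\ref{thm:tame}.
\end{proof}

The next lemma is the usual product decomposition of multilinear formulas (see \cite{HY11,SY10}), together with the slicing of \cite{CKSS24} at the leaves.

\begin{lemma}\label{lem:decomp}
If $f$ has a $w$-extended formula with at most $s$ leaves, then $f$ is $(s,w^{L-1},L,3^L)$-decomposable for every $L\geq2$.
\end{lemma}

\begin{proof}
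We construct the decomposition for all $L\geq1$ and all $X$ with $|X|\geq3^L$, by induction on $L$ and, for fixed $L$, on $s$. The case $L=1$ is trivial, so let $L\geq2$. When we use the induction hypothesis for a subformula, we may assume that the factors involve only the variables of that subformula, by setting all others to zero. Write $X_v=\var(v)\cap X$.

Suppose first that $|X_{\mathrm{root}}|\leq2|X|/3$. Choose $X'$ with $X_{\mathrm{root}}\subseteq X'\subseteq X$ and $|X'|=\lfloor2|X|/3\rfloor\geq|X|/3$. Decompose $f$ on $X'$ with $L-1$ parts, each of size at least $|X'|/3^{L-1}\geq|X|/3^L$. Then add the part $X\setminus X'$, with the factor $1$, to every term.

Otherwise, walk down from the root, always moving to a child with the larger set $X_v$. Stop at the first node $v$ that is a leaf or has $|X_v|\leq2|X|/3$. Then $|X_v|>|X|/3$. Let the subformula at $v$ have $s_v$ leaves and compute $f_v$. We have
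\[
f=A\cdot f_v+B,
\]
where $A$ is the product of the off-path children of the product gates above $v$, and $B$ results from replacing $v$ by zero. The polynomial $A$ is multilinear and involves no variable of $\var(v)$. Either $B=0$, or $B$ has a $w$-extended formula with at most $s-s_v$ leaves. By induction, $B$ contributes at most $s-s_v$ terms. It remains to write $A\cdot f_v$ with at most $s_v$ terms.

\paragraph{\underline{Case $|X_v|\leq2|X|/3$:}}
Decompose $f_v$ on $X_v$ into at most $s_v$ terms with $L-1$ parts, each of size at least $|X_v|/3^{L-1}\geq|X|/3^L$. Add the part $X\setminus X_v$, with the factor $A$, to every term.

\paragraph{\underline{Case $|X_v|>2|X|/3$:}}
Then $v$ is a leaf. Cut its matrix product into $L$ consecutive segments, each containing at least $\lfloor|X_v|/L\rfloor\geq|X|/(3L)\geq|X|/3^L$ variables of $X$. Summing over the matrix indices at the $L-1$ cuts writes $f_v$ as a sum of $w^{L-1}$ products, with one factor for each segment. Add $X\setminus X_v$ to the first part and multiply the first factor by $A$. This expresses $A\cdot f_v$ as a single term.
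\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extended}]
Apply Lemma~\ref{lem:decomp} with $L=\lceil\sqrt{\log s}\rceil+1$. Then $K=3^L=2^{O(\sqrt{\log s})}$, $t^{1/L}\leq2^{\sqrt{\log s}}$ and $\log r\leq L\log w$. Theorem~\ref{thm:decomp} gives the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As observed in \cite{Raz09}, we may assume that the children of each product gate contain disjoint sets of variables. Indeed, suppose that a variable appears below both children. Since the product is multilinear, one child computes a polynomial that does not depend on this variable. Replace the variable by zero below that child, and repeat. This keeps the formula multilinear, and changes neither its size nor the polynomial that it computes.

Variables and constants are ROABPs of width one, so we now have a $1$-extended formula. Since $n\leq s$, we have $\log^{O(1)}n\leq2^{O(\sqrt{\log s})}$, and Theorem~\ref{thm:extended} completes the proof.
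\end{proof}

\appendix
\section{Proof of the Covering Lemma}\label{sec:app}

Recall that $d$ is a pseudometric on $X\subseteq[n]$, that $P\subseteq X$, and that $0<\eta\leq1$.

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Start with $U=X$, and repeat the following step until $U$ is empty. Pick $u\in U$, and let $C_j=\{v\in U:d(u,v)\leq j\gamma\}$. Take the least $j\geq0$ with
\[
|P\cap C_{j+1}|\leq(1+\eta)\,|P\cap C_j|.
\]
Output $C_{j+1}$ as the next set $X_e$, and delete $C_j$ from $U$. The procedure terminates because $u\in C_j$.

If $j\geq1$, then minimality gives $|P\cap C_1|\geq1$ and
\[
n\geq|P\cap C_j|\geq(1+\eta)^{j-1}\geq2^{\eta(j-1)}.
\]
So in all cases $j+1\leq2+(\log n)/\eta\leq\Lambda/\eta$. This proves the first property.

Let $V\subseteq X$ be non-empty and of diameter at most $\gamma$, and consider the first step that deletes an element of $V$. At the start of that step $V\subseteq U$, and $V$ meets $C_j$. By the triangle inequality, $V\subseteq C_{j+1}$. This proves the second property.

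Finally, the deleted sets partition $X$. Summing the stopping inequality over all steps gives $\sum_e|P\cap X_e|\leq(1+\eta)|P|$.
\end{proof}

\end{document}
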